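# Coulomb scattering of N infraparticles in the massless Nelson model at arbitrary coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct isometric wave operators for any number of electrons and photons in the infrared-singular massless Nelson model, with no infrared regularization and no restriction on the coupling constant. Every configuration of distinct subluminal velocities is realized. The asymptotic dynamics is explicit and contains the soft photon clouds and a relativistic Coulomb phase. The spectral input is also new: on an open set of full measure in the non-Cherenkov region, the mass shell is $C^3$ and the dressed one-electron state is unique and $C^1$ in the momentum.

## 1. Introduction

### 1.1 Earlier results

In the massless Nelson model an electron is an infraparticle: it is always accompanied by infinitely many soft photons. Building on Fröhlich [Fr], Pizzo [Pi] constructed scattering states of **one** electron at weak coupling. Beaud, Dybalski and Graf [BDG] found a cutoff-free formula for such states, again at weak coupling.

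Dybalski and Pizzo [DP1–DP4] began a programme whose stated goal is the scattering of **two** electrons. At weak coupling they treated two infrared-regular particles [DP1], and one infrared-regular particle with one electron [DP4]. Candidate formulas for several electrons, in the spirit of Dollard [Do] and Kulish–Faddeev [KF], appear in [Dy, DP4]. To my knowledge the problem has remained open, even for two electrons at weak coupling.

The best spectral results are the following.

- At weak coupling the mass shell is analytic [AH].
- At weak coupling, the first two momentum derivatives of the ground state with infrared cutoff $\sigma$ are $O(\sigma^{-\delta})$ [DP2]. That paper conjectures that the first derivative of the *dressed* ground state is bounded uniformly in $\sigma$. Differentiability of the limiting vector is described as unsettled in [BDG].
- At arbitrary coupling, dressed ground states exist for almost every $|p|<1$ [HHS]. Their uniqueness and continuity in $p$ are left open there.

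We solve the scattering problem for every number of electrons and every coupling, and we settle these spectral questions.

### 1.2 The model

Let $\mathcal F$ be the symmetric Fock space over $L^2(\mathbb R^3)$, with vacuum $\Omega_0$ and number operator $\mathcal N$. Put $\omega=|k|$, $H_f=d\Gamma(\omega)$, $P_f=d\Gamma(k)$, $\Phi(g)=a^*(g)+a(g)$ and $W(g)=e^{a^*(g)-a(g)}$. We write $\langle g,h\rangle=\int\bar gh$ whenever the integral converges. Then
$$W(g)^*a(k)W(g)=a(k)+g(k),\qquad W(g)W(h)=e^{-i\operatorname{Im}\langle g,h\rangle}W(g+h).$$

Fix any real $\lambda\ne0$ and a real radial $\rho\in C_0^\infty(\{|k|<\Lambda\})$ with $\rho(0)=1$. Set $v=\lambda\rho/\sqrt{2\omega}$. The Hamiltonian on $\mathcal H=L^2(\mathbb R^{3N};\mathcal F)$ is
$$H=-\tfrac12\sum_{j=1}^N\nabla_{x_j}^2+H_f+\sum_{j=1}^N\Phi(e^{-ik\cdot x_j}v).$$
The total momentum is $\mathbf P=-i\sum_j\nabla_{x_j}+P_f$. The one-electron fibers and the mass shell are
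$$H(p)=\tfrac12(p-P_f)^2+H_f+\Phi(v),\qquad E(p)=\inf\operatorname{spec}H(p).$$

For real $f$ supported in $|k|\le\Lambda$ with $\omega^{1/2}f\in L^2$, define
$$\pi^f(p)=p-P_f+\Phi(kf)-\int kf^2,$$
$$H^f(p)=\tfrac12\pi^f(p)^2+H_f+\Phi(v-\omega f)+\int(\omega f^2-2vf).$$
If $f\in L^2$, then $H^f(p)=W(f)H(p)W(f)^*$. The relevant choice is not in $L^2$:
$$f_u=v/\omega_u,\qquad \omega_u=\omega-u\cdot k,\qquad |u|<1.$$

The *non-Cherenkov region* $\mathcal S$ is the set of $p$ for which there is $\gamma>0$ with
$$E(p-k)-E(p)\ge-(1-\gamma)|k|\quad\text{for all }k.$$
Put $\Delta(p,q)=|q|^2+2E(p)-E(p+q)-E(p-q)$ and
$$\mathcal R=\{p\in\mathcal S:\ \sup_{q\neq0}\Delta(p,q)/|q|^2<\infty\}.$$

### 1.3 Results

**Theorem A (one electron).** *For every coupling $\lambda$:*

*(a) $\mathcal R$ is open, $\mathcal S\setminus\mathcal R$ is a null set, $\{|p|<1\}\subset\mathcal S$, and $0\in\mathcal R$. The gradient $\nabla E$ maps $\mathcal R$ onto $\{|u|<1\}$.*

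*(b) $E\in C^s_{\rm loc}(\mathcal R)$ for all $s<4$.*

*(c) For $p\in\mathcal R$ and $u=\nabla E(p)$, the number $E(p)$ is a simple eigenvalue of $H^{f_u}(p)$. It has a unit eigenvector $\phi_p$ with $\langle\Omega_0,\phi_p\rangle>0$. The dressed ground states with infrared cutoff $\sigma$ converge to $\phi_p$ in $C^s_{\rm loc}(\mathcal R;\mathcal F)$ as $\sigma\to0$, for all $s<2$.*

*(d) For every $\kappa\ge1$, the map $p\mapsto\kappa^{\mathcal N}\phi_p$ is $C^1$. Moreover $a(k)\phi_p=0$ for $|k|\ge\Lambda$, and locally uniformly in $p$,*
$$\|a(k)\phi_p\|\le C|k|^{-1},\qquad\|\partial_k^\alpha a(k)\phi_p\|\le C_\alpha|k|^{-3/2-|\alpha|}.\tag{1}$$

Part (c) with $s=1$ proves the conjecture of [DP2], locally uniformly in $p$.

To state the main theorem, write $P=(p_1,\dots,p_N)$, $\mathcal E(P)=\sum_jE(p_j)$ and $\mathbf u(P)=\nabla\mathcal E(P)$. Let
$$\mathcal V=\{\mathbf u=(u_1,\dots,u_N):|u_j|<1,\ u_i\ne u_j\text{ for }i\neq j\},\qquad \mathcal D=\{P\in\mathcal R^N:\mathbf u(P)\in\mathcal V\}.$$
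By Theorem A, $\mathcal D$ is open and $\mathbf u(\mathcal D)=\mathcal V$. In the weak coupling setting of [DP2], $E$ is $C^2$ and strictly convex on $|p|<1/3$, so $\mathcal D$ contains all tuples of distinct momenta from that ball.

For $\mathbf u\in\mathcal V$ define the cloud, the Coulomb coefficient and the dressing operator:
$$F_{\mathbf u}=\sum_jf_{u_j},\qquad \Theta(\mathbf u)=\sum_{i<j}\frac{2\pi^2\lambda^2}{\sqrt{|u_i-u_j|^2-|u_i\times u_j|^2}},$$
$$U_{\mathbf u}(t,x)=\exp\Big(i\sum_j\int F_{\mathbf u}f_{u_j}\sin(\omega t-k\cdot x_j)\,dk\Big)\,W\Big(\sum_jf_{u_j}(e^{-i\omega t}-e^{-ik\cdot x_j})\Big).$$

Put $\theta_0=\omega t$ and $\theta_j=k\cdot x_j$. Define $I_{t,x}=\Gamma(\iota)$, from $\mathcal F^{\otimes(N+1)}$ to $\mathcal F$, by
$$\iota(g_0,\dots,g_N)=\sum_{j=0}^Ne^{-i\theta_j}g_j.$$
This operator evolves factor $0$ freely, translates factor $j$ to $x_j$, and takes the symmetric product. It is defined on the domain of $(N+1)^{\mathcal N/2}$.

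The asymptotic space is $\mathcal H_{\rm as}=L^2(\mathcal D;\mathcal F)$. Let $\mathcal C$ be the dense subspace spanned by the vectors $h(P)a^*(g_1)\cdots a^*(g_n)\Omega_0$, with $n\geq0$, $h\in C_0^1(\mathcal D)$ and $g_i\in C_0^\infty(\mathbb R^3\setminus0)$. For $\Xi\in\mathcal C$ put $\hat\Xi(P)=\Xi(P)\otimes\phi_{p_1}\otimes\dots\otimes\phi_{p_N}$ and
$$(\mathcal J_t\Xi)(x)=(2\pi)^{-3N/2}\int e^{i(P\cdot x-t\mathcal E(P))}\;t^{\,i\Theta(\mathbf u(P))}\;U_{\mathbf u(P)}(t,x)\,I_{t,x}\hat\Xi(P)\,dP.\tag{2}$$
For one electron and no additional photons, this is the formula of [BDG].

**Theorem B (scattering).** *For every $\lambda$, every $N\ge1$ and every $\Xi\in\mathcal C$, the limit*
$$\Omega^+\Xi=\lim_{t\to\infty}e^{itH}\mathcal J_t\Xi$$
*exists in $\mathcal H$, with error $O(t^{-1/13})$. The map $\Omega^+$ extends to an isometry $\mathcal H_{\rm as}\to\mathcal H$. With $F=F_{\mathbf u(P)}$, it has the following properties.*

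*(a) It intertwines the unitary groups of $H$ and $\mathbf P$ with those of*
$$\mathcal E(P)+\int\omega\,(a+F)^*(a+F)\,dk\quad\text{and}\quad\sum_jp_j+\int k\,(a+F)^*(a+F)\,dk.$$

*(b) For bounded continuous $m$, $\;e^{itH}m(x/t)e^{-itH}\Omega^+\to\Omega^+m(\mathbf u(P))$ strongly.*

*(c) If $(1+\omega^{-1/2})g\in L^2$, then $e^{itH}W(e^{-i\omega t}g)e^{-itH}\Omega^+\to\Omega^+e^{-2i\operatorname{Im}\langle g,F\rangle}W(g)$ strongly.*

*(d) It intertwines permutations of the electrons, so it restricts to the Bose and Fermi sectors.*

Time reversal gives $\Omega^-$, and hence an infrared-finite scattering operator $(\Omega^+)^*\Omega^-$. We keep the ultraviolet cutoff, and we do not prove asymptotic completeness.

### 1.4 Method

A bound on second differences of $E$ gives a form bound on the electron velocity, which replaces smallness of $\lambda$. We combine it with compactness, as in [GLL, HHS], and with a Perron–Frobenius argument on Poisson space. This yields a spectral gap of order $\sigma$. An improvement-of-flatness iteration, in the spirit of elliptic regularity theory [Sa], then spreads regularity from a single point to a neighbourhood.

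For scattering we use Cook's method. The exact one-electron cancellation found in [BDG] persists for $N$ electrons, up to explicit interaction terms. A Fourier expansion in the velocities controls these terms with logarithmic losses. No time-dependent infrared cutoff is needed; shifting such a cutoff was the obstruction identified in [DP4].

## 2. Preliminaries

Let $\mathcal F_\sigma\subset\mathcal F$ be the Fock space over $\{|k|\ge\sigma\}$. Restricting the form of $H(p)$ to $\mathcal F_\sigma$ defines $H_\sigma(p)$. Its spectral infimum $E_\sigma(p)$ decreases to $E_0(p)=E(p)$ as $\sigma\to0$.

The function $e_\sigma(p)=\frac12|p|^2-E_\sigma(p)$ is a supremum of affine functions, hence convex. The convergence is therefore locally uniform, and $\Delta(p,q)\geq0$ is the second difference of $e_0$.

The standard bound $\|a(g)\xi\|\le\|\omega^{-1/2}g\|\|H_f^{1/2}\xi\|$ gives
$$(p-P_f)^2+H_f\le2H_\sigma(p)+C.\tag{3}$$
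It also shows that the forms $H^f(p)$ are closed on the form domain of $H_f+P_f^2$. As bounded forms on that space, they depend continuously on $(p,\omega^{1/2}f)\in\mathbb R^3\times L^2$. So $H^f(p)$ is norm-resolvent continuous in these variables. Approximating $f$ by $L^2$ functions gives $\inf\operatorname{spec}H^f(p)=E(p)$. Finally,
$$H^{f_u}(p)=d\Gamma(\omega_u)+\tfrac12(\pi^{f_u}(p)-u)^2+u\cdot p-\tfrac12|u|^2-\int v^2/\omega_u.\tag{4}$$

**Proof of Theorem A(a), except openness.** Since $E$ is bounded below, only small $q$ matter in the definition of $\mathcal R$. Alexandrov's theorem on second differentiability of convex functions shows that $\mathcal S\setminus\mathcal R$ is null. At points of $\mathcal R$, convexity implies that $E$ is differentiable, and $|\nabla E|<1$ there.

Gross's inequality $E(p)\ge E(0)$ [Gr] gives $0\in\mathcal R$. With $r=|p|$, write $E=E(0)+r^2/2-c(r)$. Then $c$ is convex and nondecreasing, and $0\le c\le r^2/2$. We claim that $E(r')-E(r)\ge-r|r'-r|$.

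- For $r'\le r$, use monotonicity of $c$.
- For $r<r'\le2r$, use $c(r')-c(r)\le(r'-r)c(2r)/r\le2r(r'-r)$.
- For $r'>2r$, use $E(r')-E(r)\ge-r^2/2$.

Hence $\{|p|<1\}\subset\mathcal S$.

By (4), $E(p)\ge b|p|-C_b$ for every $b<1$. So for $|u|<1$ the function $E(p)-u\cdot p$ attains its minimum. At a minimizer, $E(p+q)\ge E(p)+u\cdot q$. This gives $p\in\mathcal S$, $\Delta(p,q)\le|q|^2$ and $\nabla E(p)=u$. ∎

**Lemma 1 (uniqueness).** *Let $p\in\mathcal S$ and $|u|<1$. No ground state of $H^{f_u}(p)$ is orthogonal to $\Omega_0$. In particular, the ground state space has dimension at most one.*

*Proof.* Write $f=f_u$. Photons outside $\{v\ne0\}$ do not couple. If they have total momentum $K$ and energy $T$, the operator is bounded below by $E(p-K)+T\ge E(p)+\gamma T$. So we may restrict to the Fock space over $\{v\ne0\}$.

Let $\eta$ be the Poisson process with intensity $f^2dk$. It has infinitely many points, but $\sum_{k\in\eta}|k|<\infty$ almost surely. Write $\varepsilon(h)=e^{a^*(h)}\Omega_0$. For $|g(k)|\le C|k|$, the assignment
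$$\varepsilon(-fg)\longmapsto e^{-\int gf^2}\prod_{k\in\eta}(1+g(k))$$
extends to the Wiener–Itô unitary onto $L^2$ of the process.

Under this unitary, $p-\pi^f(p)$ becomes multiplication by $\sum_{k\in\eta}k$. Indeed, the displayed vectors span a common core, and both operators have the matrix elements
$$e^{\int\bar g'gf^2}\int k(1+\bar g')(1+g)f^2.$$

The operator $e^{-t\,d\Gamma(\omega_u)}$ acts by $g\mapsto e^{-t\omega_u}g$. It is the Markov operator that keeps each point with probability $e^{-t\omega_u}$ and adds an independent Poisson process of intensity $(1-e^{-t\omega_u})f^2$; compare [Su]. It preserves positivity, and its top eigenvalue is simple, with eigenfunction $1$. It is therefore irreducible.

Since $\pi^f+P_f$ is $H_f^{1/2}$-bounded, (4) is the form sum of $d\Gamma(\omega_u)$ and a multiplication operator $V$ that is bounded below. Put $V_n=\min(V,n)$. Monotone convergence of forms gives, in the strong resolvent sense and with uniform lower bounds,
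$$d\Gamma(\omega_u)+V_n\to H^f(p),\qquad H^f(p)-V_n\to d\Gamma(\omega_u).$$
Under these conditions, positivity preservation and irreducibility pass to $e^{-tH^f(p)}$ [RS, Theorem XIII.45]. By the Perron–Frobenius theorem [RS, Theorem XIII.43], any ground state is a multiple of a strictly positive function. The vacuum corresponds to the function $1$. ∎

Until the end of Section 5 we fix $p_*\in\mathcal R$. Constants never depend on $\sigma$ or on $p$ near $p_*$.

**Lemma 2.** *There are a closed ball $\mathcal U$ centred at $p_*$ and $\gamma\in(0,1)$ such that, for $p\in\mathcal U$ and all small $\sigma\ge0$,*
$$E_\sigma(p-k)-E_\sigma(p)\ge-(1-\gamma)|k|\quad\text{for all }k.\tag{5}$$
*Moreover, with $T=d\Gamma(\omega1_{|k|<\sigma})$,*
$$0\le E_\sigma(p)-E(p)\le C\sigma,\qquad\|T\xi\|\le C\|(H(p)-E(p))\xi\|+C\sigma\|\xi\|.\tag{6}$$

*Proof.* Let the inequality defining $\mathcal S$ hold at $p_*$ with constant $2\gamma$. Subgradients of $e_\sigma$ at $p$ converge to $\nabla e_0(p_*)$ as $(p,\sigma)\to(p_*,0)$ [Ro, Theorem 24.5]. So for some $\delta>0$ and all small $\sigma$, $E_\sigma$ is $(1-\gamma)$-Lipschitz on $B(p_*,2\delta)$. This gives (5) for $|k|\le\delta$. For $|k|>\delta$, use
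$$E_\sigma(p-k)\ge E(p_*)-(1-2\gamma)|k|-|p-p_*|$$
and take $\mathcal U$ and $\sigma$ small.

Let $K=d\Gamma(k1_{|k|<\sigma})$ and $X=H_\sigma(p-K)+T-E_\sigma(p)$. Then
$$H(p)=E_\sigma(p)+X+\Phi(v1_{|k|<\sigma}).$$
By (5), $X\ge\gamma T$. Completing the square gives the first part of (6). Since $X$ commutes with $T$, we also have $\gamma\|T\xi\|\le\|X\xi\|$. The second part follows from $\|\Phi(v1_{|k|<\sigma})\xi\|\le\frac\gamma2\|T\xi\|+C\sigma\|\xi\|$. ∎

## 3. Flatness implies a spectral gap

Call $p\in\mathcal U$ **$(A,\sigma)$-flat** if $\Delta(p,q)\le A(|q|^2+\sigma)$ for all $q$. A convex function $e$ with subgradient $w$ at $p$ satisfies
$$0\le e(p+q)-e(p)-w\cdot q\le e(p+q)+e(p-q)-2e(p).\tag{7}$$
It follows that
$$p\text{ is }(A,\sigma)\text{-flat},\quad p'\in\mathcal U,\quad|p'-p|\le\sqrt\sigma\quad\Longrightarrow\quad p'\text{ is }(4A,\sigma)\text{-flat}.\tag{8}$$

In this section $p$ is $(A,\sigma)$-flat, $\sigma>0$ is small, and constants may depend on $A$. Choose $u$ so that $p-u$ is a subgradient of $e_\sigma$ at $p$. By (5), $|u|\le1-\gamma$. On $\mathcal F_\sigma$ put
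$$L=H_\sigma(p)-E_\sigma(p),\qquad Y=p-P_f-u,\qquad f=f_u1_{|k|\ge\sigma},\qquad b(k)=a(k)+f(k).$$
For $\mathbf k=(k_1,\dots,k_n)$ with $|k_i|\ge\sigma$, write $\underline k=\sum k_i$ and $|\mathbf k|=\sum|k_i|$. Set
$$L_{\mathbf k}=H_\sigma(p-\underline k)+|\mathbf k|-E_\sigma(p)\ \ge\ \gamma|\mathbf k|.$$
The notation $\mathbf k\setminus i$ means that $k_i$ is omitted.

**Lemma 3.** *For $r\ge\sigma$ and $\sigma\le|k_i|\le\Lambda$, the following form inequalities hold, the first two for each vector component:*
$$\pm Y\le Cr^{-1/2}(L+r),\qquad\pm(Y-\underline k)\le C|\mathbf k|^{-1/2}L_{\mathbf k},\qquad L_{\mathbf k}\le C(L_{\mathbf k\setminus i}+|k_i|).\tag{9}$$

*Proof.* By (6), the second difference of $e_\sigma$ at $p$ is at most $\Delta(p,q)+C\sigma$. The inequality $H_\sigma(p+q)\ge E_\sigma(p+q)$ and (7) then give
$$L+q\cdot Y\ge E_\sigma(p+q)-E_\sigma(p)-u\cdot q-\tfrac12|q|^2\ge-C(|q|^2+\sigma).\tag{10}$$
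Taking $|q|=\sqrt r$ proves the first inequality.

Now let $r=|\mathbf k|$. If $r$ is below a small constant, then
$$L_{\mathbf k}\ge L+\gamma r-\underline k\cdot Y\ge\tfrac\gamma2(L+r),$$
and the second inequality follows from the first. Otherwise (3) gives $(Y-\underline k)^2\le CL_{\mathbf k}$, and we use $\pm y\le r^{-1/2}y^2+r^{1/2}$.

Finally, (3) gives $L_{\mathbf k}-L_{\mathbf k\setminus i}\le C|k_i|(L_{\mathbf k\setminus i}+1)$. ∎

We use the standard pull-through formula $a(k)L=L_ka(k)+v(k)$ and its iterates. They hold for almost all momenta on vectors in bounded spectral subspaces of $L$; see [Fr] and [DP2, Appendix D]. With $b_{\mathbf k}=\prod_ib(k_i)$, they read
$$b_{\mathbf k}L=L_{\mathbf k}b_{\mathbf k}+\sum_if(k_i)\big(k_i\cdot(Y-\underline k)+\tfrac12|k_i|^2\big)b_{\mathbf k\setminus i}+\sum_{i<j}f(k_i)f(k_j)\,k_i\cdot k_j\,b_{\mathbf k\setminus i,j}.\tag{11}$$
For $n=1$ this follows from $v=\omega_uf$. For larger $n$, use $b(k)Y=(Y-k)b(k)+kf(k)$.

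**Lemma 4 (gap).** *There are $\sigma_A,c_A>0$ such that, for $\sigma\le\sigma_A$, the projection $1_{[0,\gamma\sigma/2]}(L)$ has rank one. Let $\psi$ be the corresponding unit ground state and $\phi=W(f)\psi$. Then $|\langle\Omega_0,\phi\rangle|\ge c_A$. The vector $\phi$ has no photons with $|k|\ge\Lambda$, and it satisfies (1) for $|k|>\sigma$.*

*Proof.* Let $\xi$ be a unit vector in the range of the projection. Then $\|L^n\xi\|\le(\gamma\sigma/2)^n$, while $\|L_k^{-1}\|\le(\gamma|k|)^{-1}$. Iterating the one-photon case of (11) gives
$$b(k)\xi=-f(k)\sum_{n\ge0}L_k^{-n-1}\big(k\cdot Y-\tfrac12|k|^2\big)L^n\xi.\tag{12}$$
The remainder tends to zero in $L^2(dk;\mathcal F)$ because $\mathcal N\le H_f/\sigma$.

By (9),
$$\|L_k^{-1}(k\cdot Y-\tfrac12|k|^2)L^n\xi\|\le C|k|^{1/2}\|L^n\xi\|.$$
Hence $\|b(k)\xi\|\le C|k|^{-1}$. For $\sigma<|k|\le\Lambda$, (3) gives
$$\|\partial_k^\alpha L_k^{-n-1}\|\le C_\alpha(n+1)^{|\alpha|}|k|^{-|\alpha|}(\gamma|k|)^{-n-1}.$$
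We may therefore differentiate (12). Since $a(k)W(f)=W(f)b(k)$, the vector $W(f)\xi$ satisfies (1) for $|k|>\sigma$ and has the stated support.

It remains to show that $|\langle\Omega_0,W(f)\xi\rangle|\ge c_A$ for *every* such $\xi$ when $\sigma$ is small. This also forces rank one.

Suppose not. Then there are sequences $\sigma_n\to0$, $p_n\to p\in\mathcal U$, $u_n\to u$ and corresponding vectors $\eta_n=W(f_n)\xi_n$ with $\langle\Omega_0,\eta_n\rangle\to0$. By the bounds just proved:

- the expected photon number in $\eta_n$ is bounded;
- the expected number of photons with $|k|<r$ is at most $Cr$;
- for fixed $l$ and $r>0$, the $l$-photon wave functions have uniformly bounded support and are eventually bounded in $H^1(\{|k_i|>r\text{ for all }i\})$.

By Rellich's theorem, a subsequence converges in norm to a unit vector $\eta\perp\Omega_0$. By (6), $\langle\eta_n,H^{f_n}(p_n)\eta_n\rangle\le E(p_n)+C\sigma_n$. Norm-resolvent continuity shows that $\eta$ is a ground state of $H^{f_u}(p)$. This contradicts Lemma 1. ∎

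**Lemma 5 (photon number).** *In the setting of Lemma 4,*
$$\|\mathcal N^m\psi\|\le C_m|\log\sigma|^m\quad(m\in\mathbb N),\qquad\|\kappa^{\mathcal N}\phi\|\le C_\kappa\quad(\kappa\ge1).$$

*Proof.* We have $L_{\mathbf k}a_{\mathbf k}\psi=-\sum_iv(k_i)a_{\mathbf k\setminus i}\psi$. Induction gives Fröhlich's bound
$$\|a_{\mathbf k}\psi\|\le\prod_i\frac{|v(k_i)|}{\gamma|k_i|}.$$
This implies the first assertion, and also
$$\|a_{\mathbf k}\phi\|=\|b_{\mathbf k}\psi\|\le C^n\prod_i|k_i|^{-3/2}.\tag{13}$$

For a better infrared bound, put $y_{\mathbf k}=|\mathbf k|^{-1/2}\|L_{\mathbf k}^{1/2}b_{\mathbf k}\psi\|$ and $y_\emptyset=1$. Then $\|b_{\mathbf k}\psi\|\le Cy_{\mathbf k}$. By (9) and (11),
$$y_{\mathbf k}\le\frac C{|\mathbf k|^{1/2}}\sum_i\frac{y_{\mathbf k\setminus i}}{|k_i|^{1/2}}+\frac C{|\mathbf k|}\sum_{i<j}\frac{y_{\mathbf k\setminus i,j}}{|k_i|^{1/2}|k_j|^{1/2}},$$
with $C$ independent of $n$. Let $z_n=\operatorname{ess\,sup}y_{\mathbf k}\prod_i|k_i|$. Since $\sum_i|k_i|^{1/2}\le(n|\mathbf k|)^{1/2}$, we get $z_n\le C\sqrt n\,z_{n-1}+Cn\,z_{n-2}$. Hence
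$$\|a_{\mathbf k}\phi\|\le C^n\sqrt{n!}\,\prod_i|k_i|^{-1}.\tag{14}$$

If $\mathcal N_B$ counts the photons in a set $B$, then
$$\langle\phi,(1+\mu)^{\mathcal N_B}\phi\rangle=\sum_n\frac{\mu^n}{n!}\int_{B^n}\|a_{\mathbf k}\phi\|^2\,d\mathbf k.$$
For $B=\{|k|<r\}$, (14) bounds this by $\sum_n(C\mu r)^n$, which converges if $r=r(\mu)$ is small. For the complement, (13) gives the bound $(\Lambda/r)^{C\mu}$. Take $1+\mu=\kappa^4$ and apply the Cauchy–Schwarz inequality. ∎

## 4. Regularity of the mass shell

Define $\Sigma_\sigma(u)=\int_{|k|<\sigma}v^2/\omega_u$. This function and all its derivatives are $O(\sigma)$ on $|u|\le1-\gamma$.

**Lemma 6.** *Let $p$ be $(A,\sigma)$-flat, with $0<\sigma\le\sigma_A$. Then $E_\sigma$ and a real unit ground state $\psi_\sigma$ are analytic near $p$. At $p$,*
$$\|\partial^\alpha\psi_\sigma\|\le C_{A,\alpha}\sigma^{-|\alpha|/2}\quad(|\alpha|\geq0),\qquad|\partial^\alpha E_\sigma|\le C_{A,\alpha}\sigma^{1-|\alpha|/2}\quad(|\alpha|\ge2).\tag{15}$$
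*The function $\tilde E_\sigma=E_\sigma-\Sigma_\sigma(\nabla E_\sigma)$ obeys the same derivative bounds as $E_\sigma$, and*
$$|E(p)-\tilde E_\sigma(p)|\le C_A\sigma^2.\tag{16}$$

*Proof.* We have
$$H_\sigma(p+q)=E_\sigma(p)+u\cdot q+\tfrac12q^2+L+q\cdot Y.$$
By (9), $\|(L+\sigma)^{-1/2}q\cdot Y(L+\sigma)^{-1/2}\|\le C|q|/\sqrt\sigma$. By Lemma 4 and a Neumann series, the resolvent of $L+q\cdot Y$ is therefore $O(1/\sigma)$ on the circle $|z|=\gamma\sigma/4$, for complex $|q|\le c\sqrt\sigma$.

The corresponding Riesz projection is analytic, bounded and of rank one, and its eigenvalue is $O(\sigma)$. For real $q$ and small $c$, (9) gives $L+q\cdot Y>-\gamma\sigma/4$, so this eigenvalue is the lowest. Applying the projection to a real $\psi$ and normalizing gives $\psi_\sigma$. Cauchy's estimates prove (15), and the chain rule gives the bounds on $\tilde E_\sigma$. In particular $u=\nabla E_\sigma(p)$ and
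$$L\nabla\psi_\sigma=-Y\psi_\sigma,\qquad\langle\psi_\sigma,Y\psi_\sigma\rangle=0.\tag{17}$$

Using analyticity for $|q|\le c\sqrt\sigma/2$ and (10) otherwise, we obtain
$$E_\sigma(p+q)\ge E_\sigma(p)+u\cdot q-C|q|^2\quad\text{for all }q.$$
In the notation of Lemma 2, it follows that
$$H(p)\ge E_\sigma(p)+T-u\cdot K+\Phi(v1_{|k|<\sigma})-CK^2\ge\tilde E_\sigma(p)-CT^2.$$
Evaluate this on unit vectors $\xi$ with $\|(H(p)-E(p))\xi\|\to0$. By (6), $E(p)\ge\tilde E_\sigma(p)-C\sigma^2$.

For the upper bound, take $0<\sigma'<\sigma$. On the Fock space of the shell $\sigma'\le|k|<\sigma$, let $K$ be the momentum and put
$$g=f_u1_{\rm shell},\qquad\zeta=W(-g)\Omega_0,\qquad M=W(-g)\,d\Gamma(\omega_u)\,W(g).$$
Then $M\zeta=0$ and
$$H_{\sigma'}(p)=\tilde E_\sigma(p)+\Sigma_{\sigma'}(u)+L+M-K\cdot Y+\tfrac12K^2.\tag{18}$$
Also $\|K\zeta\|^2=|\int kg^2|^2+\int|k|^2g^2\le C\sigma^2$. Use the trial vector $\psi_\sigma\otimes\zeta$ and (17), and let $\sigma'\to0$. ∎

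**Proposition 7 (improvement of flatness).** *There are $A<\infty$ and a ball around $p_*$ on which $\Delta(p,q)\le A|q|^2$ for all $q$. In particular, $\mathcal R$ is open.*

*Proof.* For $p$ near $p_*$ put $\mu(r)=\max_{|q|=r}\Delta(p,q)/r^2$.

Suppose first that $p$ is $(A,\sigma)$-flat, with $\sigma$ small depending on $A$. By (8), Lemma 6 applies throughout $B(p,\sqrt\sigma)$. Let $Q=1-\nabla^2\tilde E_\sigma(p)$. Taylor's formula gives
$$|\Delta(p,q)-q\cdot Qq|\le C_A(|q|^4/\sigma+\sigma^2)\qquad(|q|\le\sqrt\sigma).$$
The largest eigenvalue $\mu_Q$ of $Q$ therefore satisfies
$$|\mu_Q|\le C_A,\qquad|\mu(r)-\mu_Q|\le C_A(r^2/\sigma+\sigma^2/r^2)\qquad(r\le\sqrt\sigma).\tag{19}$$

By assumption $\Delta(p_*,q)\le A_0|q|^2$. For any small $\sigma_0$, every $p\in B(p_*,\sqrt{\sigma_0})$ is $(4A_0,\sigma_0)$-flat. Flatness and (19) give
$$\mu(r)\le A_1\qquad\text{for }r\ge r_0:=\sigma_0^{3/4}.$$
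The constant $A_1$ is independent of $\sigma_0$. Set $A=A_1+1$.

Suppose that $\mu\le A$ on $[r,\infty)$, where $r\le r_0$. By convexity, $\Delta(p,q)$ is nondecreasing along rays in $q$. So $p$ is $(A,\sigma)$-flat with $\sigma=r^{4/3}\geq r^2$. By (19),
$$\mu(r')\le\mu(r)+C_Ar^{2/3}\qquad(r/2\le r'\le r).$$
Now choose $\sigma_0$ so small that (19) is available at all these scales and $C_A\sum_{n\ge0}(2^{-n}r_0)^{2/3}\le1$. Induction over $r=2^{-n}r_0$ gives $\mu\le A$ on $(0,\infty)$. Finally, $\mathcal U\subset\mathcal S$ by (5). ∎

We now work on this ball. Its points are $(A,\sigma)$-flat for every $\sigma$. We use the interpolation inequality
$$\|g\|_{C^s}\le C\|g\|_{C^0}^{1-s/n}\|g\|_{C^n}^{s/n}\qquad(0\le s\le n),\tag{20}$$
which also holds for Hilbert-space-valued $g$. Taking $n$ large gives, for every $\epsilon>0$,
$$\|g_\sigma\|_{C^0}\le C\sigma^\theta,\quad\|g_\sigma\|_{C^n}\le C_n\sigma^{-n/2-1}\ \text{ for all }n\quad\Longrightarrow\quad\|g_\sigma\|_{C^s}\le C_{s,\epsilon}\sigma^{\theta-s/2-\epsilon}.\tag{21}$$

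**Proof of Theorem A(b).** Apply (21) to $\tilde E_\sigma-\tilde E_{\sigma/2}$ with $\theta=2$, and sum over dyadic scales. For $s<4$ and small $\epsilon$, this gives $\|\tilde E_\sigma-E\|_{C^s}\le C\sigma^{2-s/2-\epsilon}$. ∎

Since $\nabla E_\sigma-\nabla\tilde E_\sigma=O(\sigma)$, we also obtain
$$|\nabla E_\sigma-\nabla E|\le C\sigma.\tag{22}$$

## 5. Regularity of the dressed ground state

We prove Theorem A(c) and (d). Put $f^\sigma=f_{\nabla E_\sigma}1_{|k|\ge\sigma}$ and $\phi_\sigma=W(f^\sigma)\psi_\sigma$. Choose the sign so that $\langle\Omega_0,\phi_\sigma\rangle\ge c_A$. This is the vector $\check\phi_{p,\sigma}$ of [DP2].

*Step 1: rough bounds.* Apply (20), between $C^0$ and $C^{2n}$, to each $l$-photon component of $\psi_\sigma$. Lemma 5 and (15) give
$$\|\mathcal N^m\psi_\sigma\|_{C^n}\le C\sigma^{-n/2}|\log\sigma|^{C},$$
with $C$ depending on $m$ and $n$. Also $\|f^\sigma\|_{C^n}\le C_n\sigma^{-(n-1)/2}|\log\sigma|^{1/2}$ for $n\ge1$.

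The operators $a^*(g)-a(g)$ with real $g$ commute with each other. So derivatives of $W(f^\sigma)$ are $W(f^\sigma)$ times polynomials in such operators. Consequently
$$\|\phi_\sigma\|_{C^n}\le C_n\sigma^{-n/2-1},\qquad\|\nabla\psi_\sigma\|\le\|\nabla\phi_\sigma\|+C|\log\sigma|^{1/2}.\tag{23}$$
The second bound uses the uniform bound on $\|\mathcal N\phi_\sigma\|$.

*Step 2: changing the cutoff.* For $\sigma'\in[\sigma/2,\sigma]$ we claim
$$\|\phi_{\sigma'}-\phi_\sigma\|\le C\sigma\big(\|\nabla\psi_\sigma\|+|\log\sigma|^{1/2}\big).\tag{24}$$
By (16) and (22), the scalar term in (18) equals $E_{\sigma'}(p)+O(\sigma^2)$. Consider the trial vector
$$\tilde\psi=\psi_\sigma\otimes\zeta-\sum_{i=1}^3\partial_i\psi_\sigma\otimes K_i\zeta.$$
When (18) is applied to $\tilde\psi$, the terms of order $\sigma$ cancel by (17).

For the remaining terms, note that $\|g\|\le C$ and $\|Y\nabla\psi_\sigma\|\le C(1+\|\nabla\psi_\sigma\|)$, by (3) and (17). Each factor $K$ or $M$ acting on the shell contributes $O(\sigma)$. Hence
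$$\|(H_{\sigma'}(p)-E_{\sigma'}(p))\tilde\psi\|\le C\sigma^2(1+\|\nabla\psi_\sigma\|).$$
The gap at cutoff $\sigma'$ now gives
$$\|\psi_{\sigma'}\mp\psi_\sigma\otimes\zeta\|\le C\sigma(1+\|\nabla\psi_\sigma\|).$$
By (22) and Lemma 5,
$$W(f^{\sigma'})(\psi_\sigma\otimes\zeta)=W(f^{\sigma'}-f^\sigma-g)\phi_\sigma=\phi_\sigma+O(\sigma|\log\sigma|^{1/2}).$$
The vacuum overlaps fix the sign, since the errors are $O(\sqrt\sigma)$. This proves (24).

*Step 3: bootstrap.* By (15), the right side of (24) is $O(\sqrt\sigma)$. Apply (21) with $\theta=1/2$ and $s=1$, and sum over dyadic scales. We get $\|\nabla\phi_\sigma\|\le C_\epsilon\sigma^{-\epsilon}$ for all $\epsilon>0$. By (23), the same holds for $\nabla\psi_\sigma$.

Now (24) allows any $\theta<1$ in (21). So $\phi_\sigma$ converges in $C^s$ for all $s<2$. As in Lemma 4, the limit $\phi_p$ is a ground state of $H^{f_{\nabla E(p)}}(p)$. It is unique by Lemma 1. This proves (c).

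The bounds of Lemmas 4 and 5 pass to the limit. In particular, the $l$-photon component of $\phi_p$ is $O(\kappa^{-l})$ in $C^0$ for every $\kappa$. It is also bounded in $C^{3/2}$. By interpolation, it is $O(\kappa^{-l})$ in $C^1$ for every $\kappa$. This proves (d). ∎

## 6. Existence of the wave operator

Let $t\ge2$. By linearity and a partition of unity, we may assume that $\Xi=h(P)\xi$ and $\mathbf u(\operatorname{supp}h)\subset\mathcal B$. Here $\mathcal B$ is an open ball whose concentric dilate $3\mathcal B$ has closure in $\mathcal V$.

### 6.1 Two estimates

Let $\mathsf S(x,\mathbf u)$ be bounded operators between separable Hilbert spaces, strongly measurable in $x\in\mathbb R^{3N}$ and smooth in $\mathbf u\in2\mathcal B$. Put
$$[\mathsf S]=\sup_{x,\mathbf u}\ \max_{|\beta|\le3N+3}\|\partial_{\mathbf u}^\beta\mathsf S(x,\mathbf u)\|.$$
For a vector-valued function $Z$ supported in $\operatorname{supp}h$, define
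$$(\operatorname{Op}_t(\mathsf S)Z)(x)=(2\pi)^{-3N/2}\int e^{i(P\cdot x-t\mathcal E(P))}\,\mathsf S(x,\mathbf u(P))Z(P)\,dP.$$

**Lemma 8.** *(a) $\|\operatorname{Op}_t(\mathsf S)Z\|_{L^2}\le C[\mathsf S]\,\|Z\|_{L^2}$.*

*(b) If $\mathsf S(x,x/t)=0$ whenever $x/t\in2\mathcal B$, then*
$$\|\operatorname{Op}_t(\mathsf S)Z\|_{L^2}\le Ct^{-1}\big[(1+|x|/t)^{-1}\mathsf S\big]\,\|Z\|_{H^1}.$$

*Proof.* (a) Multiply $\mathsf S$ by a cutoff in $\mathbf u$ that is supported in $\frac32\mathcal B$ and equals one on $\mathcal B$. Write the result as $\int e^{iy\cdot\mathbf u}\hat{\mathsf S}(x,y)\,dy$. Using $3N+1$ derivatives,
$$\sup_x\|\hat{\mathsf S}(x,y)\|\le C[\mathsf S](1+|y|)^{-3N-1}.$$
For each $y$, apply Plancherel's theorem to $e^{iy\cdot\mathbf u(P)-it\mathcal E(P)}Z(P)$. Then integrate over $y$.

(b) For $\mathbf u\in\frac32\mathcal B$, write $\mathsf S=(x/t-\mathbf u)\cdot\mathsf S'$. If $x/t\in2\mathcal B$, obtain $\mathsf S'$ from Taylor's formula in $\mathbf u$. Otherwise take $\mathsf S'=\mathsf S\,(x/t-\mathbf u)/|x/t-\mathbf u|^2$. Now use
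$$(x/t-\mathbf u(P))\,e^{i(P\cdot x-t\mathcal E)}=-it^{-1}\nabla_Pe^{i(P\cdot x-t\mathcal E)},$$
integrate by parts, and apply the proof of (a). ∎

On $\mathcal F^{\otimes(N+1)}$, a subscript $i\in\{0,\dots,N\}$ indicates the factor on which an operator acts, and $\mathcal N$ is the total photon number. Fix $\kappa=2\sqrt{N+1}$. Let $\mathcal X$ be the Hilbert space with norm $\|\kappa^{\mathcal N}\eta\|$. Let $\mathcal X_i$ be the Hilbert space with norm
$$\|\eta\|_i^2=\|(2\kappa)^{14\mathcal N}\eta\|^2+\int|k|^{-2/3}\|a_i(k)\eta\|^2dk+\sum_{|\alpha|\le6}\int_{k\neq0}|k|^{2|\alpha|+1}\|\partial_k^\alpha a_i(k)\eta\|^2dk.$$

For $1\le j\le N$ put $Y_j=\pi_j^{f_{u_j}}(p_j)-u_j$, with $u_j=\nabla E(p_j)$. Theorem A has two consequences:

- $\hat\Xi$ and $Y_j\hat\Xi$ are $C^1$ functions of $P$ with values in $\mathcal X$.
- For $i\ne j$, both are bounded in $\mathcal X_i$, by (1). They are then weakly continuous, hence measurable, in $\mathcal X_i$.

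**Lemma 9.** *Let $w$ be supported in $|k|\le\Lambda$, with $|\partial^\alpha w|\le C_\alpha|k|^{-1/2-|\alpha|}$. For $x/t\in3\mathcal B$ and $i\ne j$,*
$$\|a_i(e^{i(\theta_i-\theta_j)}w)\eta\|_{\mathcal X}\le Ct^{-13/12}\|\eta\|_i.$$

*Proof.* The function $(\theta_i-\theta_j)/t$ is homogeneous of degree one in $k$. Its gradient is bounded away from zero, because the velocities $x_l/t$ are distinct and subluminal.

Split the integral $\int e^{-i(\theta_i-\theta_j)}\bar w\,a_i(k)\eta\,dk$ smoothly at $|k|\sim r$. By Cauchy–Schwarz, the inner part is at most $Cr^{4/3}\|\eta\|_i$. After six integrations by parts, the outer part is at most $Ct^{-6}r^{-11/2}\|\eta\|_i$. The choice $r=t^{-7/8}$ gives $Ct^{-7/6}\|\eta\|_i$ in the unweighted norm. Conclude with
$$\|\kappa^{\mathcal N}\eta'\|\le\|\eta'\|^{13/14}\|\kappa^{14\mathcal N}\eta'\|^{1/14}.\qquad∎$$

### 6.2 An exact identity

Fix $\mathbf u$. Write $U=U_{\mathbf u}(t,x)$, $I=I_{t,x}$ and
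$$f_j=f_{u_j},\quad g_j=e^{-ik\cdot x_j}f_j,\quad G=\sum_jg_j,\quad F_t=e^{-i\omega t}F_{\mathbf u},\quad\zeta=F_t-G.$$
Then $U=e^{i\int\operatorname{Im}(\bar F_tG)}W(\zeta)$. For any derivative $\partial$,
$$W(\zeta)^*\partial W(\zeta)=a^*(\partial\zeta)-a(\partial\zeta)+i\operatorname{Im}\langle\zeta,\partial\zeta\rangle.\tag{25}$$

The quantities $\|\partial_{\mathbf u}^\beta\zeta\|^2$ and the $\mathbf u$-derivatives of the phase are bounded by
$$C\int_{|k|<\Lambda}|k|^{-3}\min\big(1,|k|(t+|x|)\big)\,dk\le C\log(t+|x|).$$
On the $n$-photon sector, $I$ has norm at most $(N+1)^{n/2}$. Hence
$$\|(\partial_{\mathbf u}^\beta U)I\eta\|\le C_\beta\log^{C_\beta}(t+|x|)\,\|(\mathcal N+1)^{-1}\eta\|_{\mathcal X}.\tag{26}$$

Formula (25) also gives
$$U^*(-i\nabla_{x_j})U=-i\nabla_{x_j}+\Phi(kg_j)-\operatorname{Re}\langle G,kg_j\rangle,$$
$$U^*(H_f-i\partial_t)U=H_f-i\partial_t-\Phi(\omega G)+\langle G,\omega G\rangle.$$
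Define, with $i,j\in\{1,\dots,N\}$,
$$A_j(x,\mathbf u)=\sum_{i\ne j}\int kf_if_j\cos k\cdot(x_i-x_j)\,dk,$$
$$V(x,\mathbf u)=-\sum_j\sum_{i\ne j}\int vf_i\cos k\cdot(x_i-x_j)\,dk,\qquad R=2\sum_j\int vF_{\mathbf u}\cos(\omega t-k\cdot x_j)\,dk.$$
Using $v=\omega_{u_j}f_j$, we obtain
$$\begin{aligned}U^*(H-i\partial_t)U={}&\sum_j\tfrac12\Big(-i\nabla_{x_j}+\Phi(kg_j)-\int kf_j^2-A_j\Big)^2+H_f-i\partial_t+V+R\\&+\sum_j\Big(u_j\cdot A_j-u_j\cdot\Phi(kg_j)+\int(\omega f_j^2-2vf_j)\Big).\end{aligned}$$

Next we move this operator through $I$. From $I=\Gamma(\iota)$,
$$-i\nabla_{x_j}I=I(-i\nabla_{x_j}-P_{f,j}),\qquad(H_f-i\partial_t)I=I\Big(\sum_{j\ge1}H_{f,j}-i\partial_t\Big),$$
$$\Phi(kg_j)I=I\big(\Phi_j(kf_j)+B_j\big),\qquad B_j=\sum_{0\le i\le N,\ i\ne j}a_i\big(e^{i(\theta_i-\theta_j)}kf_j\big).$$

Put $d_j=-i\nabla_{x_j}-A_j$. The operator $d_j+B_j$ commutes with $Y_j$. Now take $\mathbf u=\mathbf u(P)$ and use $H^{f_j}(p_j)\phi_{p_j}=E(p_j)\phi_{p_j}$. For every smooth scalar function $\nu(t,x,\mathbf u)$,
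$$(H-i\partial_t)\,e^{i(P\cdot x-t\mathcal E)}\,UI\,\nu\hat\Xi=e^{i(P\cdot x-t\mathcal E)}\,UI\Big\{\sum_j\Big[(d_j+B_j)\cdot Y_j+\tfrac12(d_j+B_j)^2\Big]+\mathcal T\Big\}\nu\hat\Xi,\tag{27}$$
where
$$\mathcal T=-i(\partial_t+\mathbf u\cdot\nabla_x)+V+R.$$
All these operations are legitimate, since $\hat\Xi$ has bounded photon momenta and all exponential moments of $\mathcal N$.

### 6.3 The scalar terms

Let $x/t\in3\mathcal B$ and $\mathbf u\in2\mathcal B$. We write $O^*(t^{-a})$ for a quantity which, together with each of its $\mathbf u$-derivatives, is bounded by $Ct^{-a}\log^Ct$.

The functions $A_j$ and $V$ are Fourier transforms, evaluated at $x_i-x_j$, of compactly supported functions with derivatives $O(|k|^{-2-|\alpha|})$. Splitting at $|k|\sim1/t$ and integrating by parts gives
$$\partial_x^\alpha A_j,\ \partial_x^\alpha V=O^*(t^{-1-|\alpha|}).\tag{28}$$

In polar coordinates,
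$$R=\lambda^2\sum_{i,j}\int_{S^2}\frac{dn}{1-u_i\cdot n}\int_0^\infty\rho(rn)^2\cos\big(r(t-n\cdot x_j)\big)\,dr.$$
The function $r\mapsto\rho(rn)^2$ is smooth and even, and $t-n\cdot x_j\ge ct$. So $R=O^*(t^{-2})$.

The even part of $vf_u$ is $\frac12\lambda^2\rho^2/(|k|^2-(u\cdot k)^2)$. A linear change of variables in the Fourier transform of $|k|^{-2}$ gives
$$\int\frac{e^{ik\cdot z}\,dk}{|k|^2-(u\cdot k)^2}=\frac{2\pi^2}{\sqrt{|z|^2-|u\times z|^2}}.$$
Since $1-\rho^2=O(|k|^2)$, inserting $\rho^2$ changes this by a term whose derivatives $\partial_z^\alpha\partial_u^\beta$ are $O(|z|^{-3-|\alpha|})$. Taking $z=t(u_i-u_j)$ yields
$$V(t\mathbf u,\mathbf u)=-\Theta(\mathbf u)/t+O^*(t^{-2}).\tag{29}$$

Choose $\chi\in C_0^\infty(3\mathcal B)$ equal to one on $2\mathcal B$. Set
$$\nu=\chi(x/t)e^{i\vartheta},\qquad\vartheta=\Theta(\mathbf u)\log t+\sum_jA_j(t\mathbf u,\mathbf u)\cdot(x_j-tu_j).$$
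The first part of $\vartheta$ cancels the Coulomb potential on the trajectory $x=t\mathbf u$. The second cancels the vector potentials $A_j$ there. Indeed,
$$d_j\nu=e^{i\vartheta}\Big[-it^{-1}\nabla_j\chi+\chi\,\big(A_j(t\mathbf u,\mathbf u)-A_j(x,\mathbf u)\big)\Big].\tag{30}$$
By (29),
$$\begin{aligned}\mathcal T\nu=e^{i\vartheta}\Big[&it^{-1}(x/t-\mathbf u)\cdot\nabla\chi+\chi\,\big(V(x,\mathbf u)-V(t\mathbf u,\mathbf u)\big)\\&+\chi\sum_j\partial_t\big(A_j(t\mathbf u,\mathbf u)\big)\cdot(x_j-tu_j)\Big]+O^*(t^{-2}).\end{aligned}\tag{31}$$
By (28), the square brackets in (30) and (31) are $O^*(t^{-1})$. Both vanish at $x=t\mathbf u$. Also $d_j^2\nu=O^*(t^{-2})$.

### 6.4 Cook's argument

Define $\Psi_t=\operatorname{Op}_t(\nu UI)\hat\Xi$. It has compact support in $x$ and bounded photon momenta. It is smooth in $(t,x)$ with values in the domain of every power of $\mathcal N$. Hence $t\mapsto\Psi_t$ is $C^1$ with values in $D(H)$, and $(H-i\partial_t)\Psi_t$ is obtained by integrating (27) over $P$.

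We estimate the terms in three groups, using (26) throughout.

1. The term $(d_j\nu)\cdot Y_j\hat\Xi$ and the bracket in (31) are $O^*(t^{-1})$ and vanish at $x=t\mathbf u$. Lemma 8(b), on $\mathcal X$, bounds their contribution by $Ct^{-2}\log^Ct$.
2. The term $d_j^2\nu$ and the remainder in (31) obey the same bound, by Lemma 8(a).
3. The remaining terms are
$$\nu B_j\cdot Y_j\hat\Xi,\qquad(d_j\nu)\cdot B_j\hat\Xi,\qquad-\tfrac i2\nu(\nabla_{x_j}\cdot B_j)\hat\Xi,\qquad\tfrac12\nu B_j^2\hat\Xi.$$
Each summand contains an annihilation operator of the form in Lemma 9, acting on a factor $i\ne j$ of $\hat\Xi$ or $Y_j\hat\Xi$. Derivatives in $\mathbf u$ preserve this form. The second factor in $B_j^2$ is absorbed by $(\mathcal N+1)^{-1}$ in (26). Lemma 8(a), on $\mathcal X_i$, gives the bound $Ct^{-13/12}\log^Ct$.

Therefore
$$\|\partial_t(e^{itH}\Psi_t)\|\le Ct^{-13/12}\log^Ct,$$
and $e^{itH}\Psi_t$ converges with error $O(t^{-1/13})$.

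Finally, $t^{i\Theta}-\nu$ vanishes at $x=t\mathbf u$. By Lemma 8(b) and (26), $\mathcal J_t\Xi\in\mathcal H$ and
$$\|\mathcal J_t\Xi-\Psi_t\|\le Ct^{-1}\log^Ct.$$
This proves the existence of $\Omega^+\Xi$, with the stated rate. ∎

## 7. Isometry and asymptotic observables

For $\Xi\in\mathcal C$ put $\mathcal I_t\Xi=\operatorname{Op}_t(I)\hat\Xi$. Lemma 8(b) lets us replace $\mathbf u(P)$ by $x/t$ in (2):
$$\mathcal J_t\Xi=1_{\mathcal V}(x/t)\,t^{i\Theta(x/t)}\,U_{x/t}(t,x)\,\mathcal I_t\Xi+o(1)\quad\text{in }\mathcal H.\tag{32}$$
It also shows that, up to $o(1)$, $\mathcal I_t\Xi$ is supported where $x/t$ lies in a fixed compact subset of $\mathcal V$. On that set, the operator in front of $\mathcal I_t\Xi$ in (32) is unitary for each $x$.

We use the following form of the Riemann–Lebesgue lemma. For distinct $i,j\in\{0,\dots,N\}$,
$$\int e^{i(\theta_i-\theta_j)}w\,dk\to0\qquad(t\to\infty),\tag{33}$$
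uniformly for $x/t$ in compact subsets of $\mathcal V$ and $w$ in compact subsets of $L^1$. For $w\in C_0^\infty(\mathbb R^3\setminus0)$ this follows by integration by parts, and in general by density.

**Lemma 10 (clustering).** *Let $m:\mathcal V\to\mathbb C$ be bounded and continuous, and let $g:\mathcal V\to L^2(\mathbb R^3)$ be continuous. Extend both by zero. For $\Xi,\Xi'\in\mathcal C$,*
$$\big\langle\mathcal I_t\Xi',\,m(x/t)W(e^{-i\omega t}g(x/t))\,\mathcal I_t\Xi\big\rangle\to\big\langle\Xi',\,m(\mathbf u(P))W(g(\mathbf u(P)))\,\Xi\big\rangle.$$

*Proof.* We prove the analogous statement with $\hat\Xi,\hat\Xi'$ replaced by arbitrary elements of $L^2(\mathcal D;\mathcal X)$, and with the limiting Weyl operator acting on factor $0$. This suffices because $\|\phi_p\|=1$.

By Plancherel's theorem, $\operatorname{Op}_t(I)$ is uniformly bounded on $L^2(\mathcal D;\mathcal X)$. So it is enough to consider vectors $h(P)\varepsilon(\mathbf g)$ and $h'(P)\varepsilon(\mathbf g')$, with $h,h'\in C_0^1(\mathcal D)$ and $\mathbf g,\mathbf g'\in L^2(\mathbb R^3)^{N+1}$.

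We have $I\varepsilon(\mathbf g)=\varepsilon(\iota\mathbf g)$. With $g_t=e^{-i\omega t}g(x/t)$,
$$\langle\varepsilon(\iota\mathbf g'),W(g_t)\varepsilon(\iota\mathbf g)\rangle=\exp\big(\langle\iota\mathbf g',\iota\mathbf g\rangle+\langle\iota\mathbf g',g_t\rangle-\langle g_t,\iota\mathbf g\rangle-\tfrac12\|g_t\|^2\big).$$
By (33), all cross terms between different factors tend to zero. So this matrix element equals $\langle\varepsilon(\mathbf g'),W_0(g(x/t))\varepsilon(\mathbf g)\rangle+o(1)$, locally uniformly in $x/t\in\mathcal V$.

Put $h_t=\operatorname{Op}_t(1)h$. It remains to note that
$$\int\overline{h'_t}\,h_t\,n(x/t)\,dx\to\int\bar h'h\,n(\mathbf u(P))\,dP$$
for bounded measurable $n$ that is continuous on $\mathcal V$. This follows from Lemma 8(b) and Plancherel's theorem for smooth $n$, and then by approximation. ∎

**Completion of the proof of Theorem B.** Formula (32) and Lemma 10, with $m=1$ and $g=0$, give
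$$\langle\Omega^+\Xi',\Omega^+\Xi\rangle=\langle\Xi',\Xi\rangle.$$
So $\Omega^+$ extends to an isometry. Property (d) is immediate from (2).

For (a)–(c) we use an elementary fact. Suppose that $T_t$ and $T$ are unitary and $(\Omega^+)^*T_t\Omega^+\to T$ weakly. Expanding the squared norm shows that $T_t\Omega^+\to\Omega^+T$ strongly.

*(b)* For $|m|=1$, apply this fact together with (32) and Lemma 10. Every bounded continuous function is a linear combination of continuous functions of modulus one.

*(c)* With $g_t=e^{-i\omega t}g$, the Weyl relations give
$$U^*W(g_t)U=e^{-2i\operatorname{Im}\langle g,F_{\mathbf u}\rangle+2i\operatorname{Im}\langle g_t,G\rangle}W(g_t).$$
By (33), $\langle g_t,G\rangle\to0$. Apply (32) and Lemma 10.

*(a)* Fix $(s,y)\in\mathbb R\times\mathbb R^3$. Put
$$\tau=e^{-i(\omega s+k\cdot y)},\qquad g=(\tau-1)F_{\mathbf u},\qquad\Xi_1=e^{-is\mathcal E-iy\cdot\sum_jp_j}\,\Gamma(\tau)\Xi.$$
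Then $(1+\omega^{-1/2})g\in L^2$ and $\Xi_1\in\mathcal C$. By the definition of $\Omega^+$,
$$e^{-isH-iy\cdot\mathbf P}\Omega^+\Xi=\lim_{t\to\infty}e^{itH}\operatorname{Op}_t\big((t+s)^{i\Theta}U'I\big)\hat\Xi_1,$$
where, again with $g_t=e^{-i\omega t}g$,
$$U'=e^{-iy\cdot P_f}U_{\mathbf u}(t+s,x-y)e^{iy\cdot P_f}=U\,e^{i\operatorname{Im}\langle F_{\mathbf u},g\rangle+2i\operatorname{Im}\langle g_t,G\rangle}\,W(g_t).$$
Replace $\mathbf u(P)$ by $x/t$ using Lemma 8(b). Then (32), (33) and Lemma 10 give
$$(\Omega^+)^*e^{-isH-iy\cdot\mathbf P}\Omega^+=e^{-is\mathcal E-iy\cdot\sum_jp_j}\,e^{i\operatorname{Im}\langle F,(\tau-1)F\rangle}\,W((\tau-1)F)\,\Gamma(\tau).$$
The right side is the unitary group generated by the operators in (a). The elementary fact, with $T_t$ constant, gives the intertwining relation. ∎
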